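\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Hb}{\mathcal{H}_{\mathrm{br}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Wong--Zakai Limits of Differential Equations Driven by Fractional Brownian Motion with $H\le1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
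Polygonal approximations of a differential equation driven by fractional Brownian motion converge to the rough path solution when the Hurst parameter $H$ exceeds $1/4$. We determine their limit for all $H\le1/4$, without renormalisation. For analytic vector fields preserving a probability measure, the limit retains only the commutative part of the equation. At distinct times, the solution is resampled independently in all directions generated by Lie brackets. If the brackets span the tangent spaces of a compact connected manifold and the fields preserve volume, then from every initial point the limit consists of independent uniform random variables which are independent of the noise. We also obtain the limit for non-degenerate compressible systems and for all linear equations.
\end{abstract}

\section{Introduction}

A system forced by correlated noise is commonly modelled by a differential equation
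\begin{equation}
\dd Y_t=\sum_{i=1}^dF_i(Y_t)\,\dd B^i_t,\qquad Y_0=y,\label{eq:main}
\end{equation}
where $F_1,\dots,F_d$ are smooth vector fields on a manifold $M$ and $B$ is a $d$-dimensional fractional Brownian motion with Hurst parameter $H$. The most direct interpretation of (\ref{eq:main}) goes back to Wong and Zakai \cite{WZ65}. One replaces $B$ by its polygonal interpolation $B^\e$ with mesh $\e$, solves the resulting ordinary differential equation, and looks for the limit of the solution $Y^\e$. If the vector fields commute, then $Y^\e_t=e^{B^\e_t\cdot F}y$ converges for every $H$ (cf. Doss \cite{Dos77}, Sussmann \cite{Sus78}). Here $e^{x\cdot F}$ is the time-one flow of $x\cdot F\triangleq\sum_ix^iF_i$.

In general, the theories of Lyons \cite{Lyo98} and Gubinelli \cite{Gub04} express the solution as a continuous function of finitely many iterated integrals of the driving path. Boedihardjo and Geng \cite{BG20} established the Lipschitz-stability of controlled paths and of solutions for every positive H\"older exponent. The deterministic theory therefore places no limit on the roughness of the noise. The obstruction is probabilistic. Coutin and Qian \cite{CQ02} proved that the iterated integrals of $B^\e$ converge when $H>1/4$, and that the L\'evy area diverges when $H\le1/4$.

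Several works have addressed the range $H\le1/4$. Rough paths above $B$ still exist (cf. Lyons--Victoir \cite{LV07}, Unterberger \cite{Unt10}, Nualart--Tindel \cite{NT11}), but they do not describe $Y^\e$. Chevyrev and Ferrucci \cite{CF26} showed that none of them is both local and square integrable. The closest result to ours is due to Hairer \cite{Hai25}. He proved that, if the mollified noise is multiplied by a vanishing constant ($\e^{1/4-H}$ when $H<1/4$), the solutions converge to a diffusion driven by the commutators $[F_i,F_j]$. By scaling, this describes the original equation during a time of order $\e^{1-4H}$.

To our knowledge, the behaviour of $Y^\e$ at times of order one has remained open outside explicitly solvable cases. In general it cannot be read off from Hairer's limit. For instance, when a ball is rolled along a planar fractional Brownian motion, that limit only spins the ball about the vertical axis and leaves the point of contact on the ball fixed.

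The present article determines this behaviour for all $H\le1/4$. Let $\Gamma$ be the group of diffeomorphisms obtained by driving (\ref{eq:main}) with closed polygons. The point $Y^\e_t$ always lies on the $\Gamma$-orbit of $e^{B^\e_t\cdot F}y$. Our main result (Theorem \ref{thm:main}) says that nothing else survives in the limit. Suppose that the vector fields are analytic and preserve a measure $\mu$, and let $\Pi$ be the orthogonal projection of $L^2(\mu)$ onto the $\Gamma$-invariant functions. Then, for $0<t_1<\dots<t_k$, bounded $g_j\in L^2(\mu)$ and every bounded random variable $G$,
\begin{equation}
\E\Big[G\prod_{j=1}^kg_j\big(Y^\e_{t_j}(y)\big)\Big]\longrightarrow\E\Big[G\prod_{j=1}^k(\Pi g_j)\big(e^{B_{t_j}\cdot F}y\big)\Big]\label{eq:limit}
\end{equation}
in $L^2_{\rm loc}(\mu)$ as functions of $y$. No non-degeneracy is assumed. When $\mu$ is a probability measure, (\ref{eq:limit}) means that the $Y^\e_{t_j}$ become conditionally independent given $B$, and that each follows the ergodic component of $\mu$ at $e^{B_{t_j}\cdot F}y$.

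On a compact connected manifold we prove convergence from every initial point to independent, identically distributed variables (Theorem \ref{thm:every}). This holds for volume-preserving fields whose brackets of length at least two span the tangent spaces. It also holds for arbitrary smooth fields whose commutators satisfy H\"ormander's condition. Linear equations are classified completely in Corollary \ref{cor:linear}. In particular, the orientations of the rolling ball at distinct positive times become independent and uniform on $SO(3)$.

The main difficulty is that rough path estimates are available only on intervals whose length tends to zero. We combine them with an energy estimate which holds on all time scales and comes from the reversibility of a Markov lift of $B$. Weak limits of functions with bounded energy turn out to satisfy two constraints. The divergence of the L\'evy area forces them to be annihilated by the commutators. The divergence of the quadratic variation then propagates this constraint to all higher brackets. Studying semigroups through such weak limits is a classical idea for Dirichlet forms (cf. Mosco \cite{Mos94}). The second mechanism is akin to the anti-Zeno effect in physics (cf. Kofman--Kurizki \cite{KK00}).

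\vspace{2mm}\noindent\textbf{Organization.} Section 2 introduces the flows and the Markov lift. Section 3 contains the estimates on short intervals. In Section 4, which is the core of the argument, we prove that measure-preserving flows lose their memory instantly. Section 5 gives a regularity estimate for the law of $Y^\e$ which is uniform in $\e$. The limit theorems are stated and proved in Section 6.

\section{Preliminary notions}

Throughout, $0<H\le1/4$, $d\ge2$ and $0<\e\le1/2$. The manifold $M$ has no boundary, and $x\cdot F$ is assumed to be complete for every $x\in\R^d$. A \textit{bracket} is a vector field $[F_{i_1},[\cdots[F_{i_{k-1}},F_{i_k}]]]$ with $k\ge2$. A Radon measure $\mu$ on $M$ is \textit{invariant} if every $e^{x\cdot F}$ preserves it.

\vspace{2mm}\noindent\textbf{Notation.} We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_\mu$ for the inner product and norm of $L^2(\mu)$, $\|\cdot\|_\infty$ for the supremum norm on $M$, and $\|\cdot\|_q$ for the norm of $L^q(\PP)$, $q<\infty$. Positive constants $c,C$ may change from line to line and never depend on $\e$.

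\subsection{Flows driven by polygons}

For a polygon $x$ with successive increments $x_1,\dots,x_m\in\R^d$, set
\[
\Phi(x)\triangleq e^{x_m\cdot F}\circ\cdots\circ e^{x_1\cdot F},\qquad K(x)g\triangleq g\circ\Phi(x).
\]
Thus $\Gamma=\{\Phi(x):x_1+\dots+x_m=0\}$, and $K(x)$ is unitary on $L^2(\mu)$ if $\mu$ is invariant. We take $B$ to be two-sided, let $B^\e$ be its interpolation on $\e\mathbb Z$, and write $K_{s,t}\triangleq K(B^\e|_{[s,t]})$. Then $K_{s,u}K_{u,t}=K_{s,t}$ and $g(Y^\e_t(y))=K_{0,t}g(y)$.

Let $\mathbf x_{s,t}$ be the signature of $x$ on $[s,t]$, truncated at level four. It belongs to the free nilpotent group $G^{(4)}(\R^d)$. The Carnot--Carath\'eodory norm $|\cdot|_{\rm cc}$ on this group is symmetric and subadditive. It is equivalent to $\max_k|\xi^k|^{1/k}$, where $\xi^k$ can be either the $k$-th level of the element or that of its logarithm (cf. \cite{FV10}, Chapter 7). Fix $\beta\in(1/5,1/4)$. For a polygon parametrised by $[0,\tau]$, put
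\[
N(x)\triangleq\sup_{0\le s<t\le\tau}\frac{|\mathbf x_{s,t}|_{\rm cc}}{((t-s)/\tau)^\beta}.
\]
For a word $w=i_1\cdots i_k$, let $F_w$ be the differential operator $F_{i_1}\cdots F_{i_k}$.

\begin{lem}\label{lem:euler}
For $g\in C_c^\infty(M)$ and every polygon $x$,
\[
\Big\|K(x)g-\sum_{|w|\le4}\mathbf x^w_{0,\tau}F_wg\Big\|\le CN(x)^5.
\]
The norm can be $\|\cdot\|_\infty$, or $\|\cdot\|_\mu$ for an invariant measure $\mu$. The constant is uniform over bounded subsets of $C_c^\infty(M)$.
\end{lem}

\begin{proof}
For $C_b^\infty$ vector fields on a Euclidean space and $N(x)\le1$, Davie's estimate (\cite{FV10}, Lemma 10.7 and Corollary 10.15) states that the solution moves by $O(N(x))$ and differs from its step-four Euler approximation by $O(N(x)^5)$. Apply it in finitely many charts, with the extra coordinate $g(Y)$. For small $N(x)$ this gives the pointwise bound on a compact neighbourhood of the support of $g$. The same estimate for the reversed polygon shows that $K(x)g$ vanishes outside that neighbourhood. If $N(x)$ is bounded below, the left hand side is at most $C(1+N(x)^4)\le CN(x)^5$.
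\end{proof}

\subsection{A reversible Markov lift of the noise}

We represent $B$ as a superposition of Ornstein--Uhlenbeck processes (cf. Carmona--Coutin \cite{CC98}, Muravlev \cite{Mur11}). Let $\mathfrak m(\dd\kappa)\triangleq c_H\kappa^{-1-2H}\dd\kappa$ on $(0,\infty)$, normalised so that $2\int(1-e^{-\kappa t})\,\dd\mathfrak m=t^{2H}$. Let $\mathfrak h\triangleq L^2(\mathfrak m;\R^d)$, with inner product $(\cdot,\cdot)$, and let $S_t$ be multiplication by $e^{-\kappa|t|}$. Consider the centred Gaussian family with covariance
\[
\E[\eta_s(f)\eta_t(h)]=(S_{t-s}f,h),\qquad s,t\in\R,\quad f,h\in\mathfrak h.
\]
Using an orthonormal basis of $\mathfrak h$, we regard $\eta_t$ as a random element of $\R^{\mathbb N}$, with law $\nu$. The process $\eta$ is stationary and reversible. It is Markov, since for $s\le t$ the variable $\eta_t(f)-\eta_s(S_{t-s}f)$ is independent of $\F_s\triangleq\sigma(\eta_u:u\le s)$. As $\eta_t(f)$ is $L^2$-continuous in $t$, this filtration is left continuous up to null sets. We realise the fractional Brownian motion as the $L^2$-limit
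\[
B^i_t-B^i_s=\lim_{a\downarrow0}(\eta_t-\eta_s)(\mathbf 1_{[a,\infty)}e_i).
\]
Thus $B_t-B_s$ is an antisymmetric function of $(\eta_s,\eta_t)$. Reversibility and the Markov property give the following form of reflection positivity (cf. \cite{JNO18}).

\vspace{2mm}\noindent\textbf{(R)} Given $\eta_s$, the paths $(B_{s+u}-B_s)_{u\ge0}$ and $(B_{s-u}-B_s)_{u\ge0}$ are independent and have the same law.

\begin{rem}\label{rem:grid}
Let $t_\e\triangleq\e\lfloor t/\e\rfloor$. As $x\to0$ in $\R^d$, we have $g\circ e^{x\cdot F}\to g$ uniformly if $g\in C_c(M)$, and in $L^2(\mu)$ if $g\in L^2(\mu)$. In all limit theorems we may therefore replace $Y^\e_t$ by $Y^\e_{t_\e}$, which is $\F_t$-measurable.
\end{rem}

\begin{lem}\label{lem:mean}
Let $t\in\e\mathbb N$. The paths $s\mapsto\E[B^\e_s|\eta_0,\eta_t]$ and $s\mapsto\E[B^\e_s|\eta_0]$ on $[0,t]$ have lengths bounded by $C_qt^H$ in $L^q(\PP)$, for every $q<\infty$.
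\end{lem}

\begin{proof}
By Gaussian regression, $\E[\eta_s(f)|\eta_0,\eta_t]=\eta_0(p_sf)+\xi(q_sf)$, where $\xi$ is an independent copy of $\eta_0$ and
\[
p_s(\kappa)=e^{-\kappa s},\qquad q_s(\kappa)=\frac{e^{-\kappa(t-s)}-e^{-\kappa(t+s)}}{(1-e^{-2\kappa t})^{1/2}}.
\]
Using $(1-e^{-z})^{-1}\le1+1/z$ and $H<1/2$, we find
\[
\int\big(|\partial_sp_s|^2+|\partial_sq_s|^2\big)\dd\mathfrak m\le C\big(s^{2H-2}+(t-s)^{2H-2}\big).
\]
Hence $\|\E[B_b-B_a|\eta_0,\eta_t]\|_q\le C_q\int_a^b(s^{H-1}+(t-s)^{H-1})\dd s$ for $0\le a<b\le t$. Summing over the grid proves the first claim. The second follows from Jensen's inequality.
\end{proof}

We also record a formula for the increments $x_k\triangleq B_{k\e}-B_{(k-1)\e}$. The correlation function $\rho$ of each component satisfies $\sum_{j\in\mathbb Z}\rho(j)=0$ and $-\rho(j)\asymp|j|^{2H-2}$ for $j\ne0$. Consequently, for every finitely supported real sequence $(a_k)$,
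\begin{equation}
\mathrm{Var}\Big(\sum_ka_kx^i_k\Big)=\frac{\e^{2H}}2\sum_{j\ne k}|\rho(j-k)|(a_j-a_k)^2.\label{eq:var}
\end{equation}

\section{Rough path estimates on short intervals}

Let $\mathbf B_{s,t}$ be the truncated signature of $B^\e$ and let $L^k_{s,t}$ be the $k$-th level of its logarithm. Then $L^2_{s,t}=\sum_{i<j}A^{ij}_{s,t}[e_i,e_j]$, where the $A^{ij}$ are the L\'evy areas. Their variance grows at the rate
\[
D_\e\triangleq\begin{cases}\e^{4H-1},&H<1/4,\\ \log(1/\e),&H=1/4.\end{cases}
\]

\begin{lem}\label{lem:area}
Let $\ell(n)=1$ if $H<1/4$ and $\ell(n)=\log n$ if $H=1/4$. Then $\E[(A^{12}_{0,n\e})^2]\le C\e^{4H}n\ell(n)$ for all $n\ge1$, and $\E[(A^{12}_{0,n\e})^2]\ge c\e^{4H}n\ell(n)$ for all large $n$.
\end{lem}

\begin{proof}
By scaling we take $\e=1$. The area vanishes for $n=1$. In general $A^{12}_{0,n}=\sum_ka_kx^2_k-\frac12B^1_nB^2_n$, where $a_k=\frac12(B^1_{k-1}+B^1_k)$ for $1\le k\le n$ and $a_k=0$ otherwise. Apply (\ref{eq:var}) conditionally on $B^1$. For distinct $j,k\in[1,n]$ we have $\E(a_j-a_k)^2\asymp|j-k|^{2H}$. These pairs contribute an amount comparable to
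\[
\sum_{1\le j<k\le n}|j-k|^{4H-2}\asymp n\ell(n).
\]
The other pairs contribute at most $Cn^{2H}\sum_{k\le n}k^{2H-1}\le Cn^{4H}$. Finally, $\E(B^1_nB^2_n)^2=n^{4H}=o(n\ell(n))$.
\end{proof}

Property (R) allows us to bound the higher levels without computing them.

\begin{lem}\label{lem:norm}
For $\tau\le1$ and $q<\infty$, we have $\|N(B^\e|_{[0,\tau]})\|_q\le C_q(D_\e\tau)^{1/4}$.
\end{lem}

\begin{proof}
We first show that $\|L^k_{0,t}\|_q\le C_q(D_\e t)^{k/4}$ for $k\le4$ and $t=2^j\e\le1$, $j\ge0$. It suffices to take $q=2$, as these variables are polynomials of bounded degree in Gaussian variables. The case $k=1$ is immediate and the case $k=2$ is Lemma \ref{lem:area}.

Reversing a path changes the sign of its logarithmic signature. By (R), the variables $-L^k_{-t,0}$ and $L^k_{0,t}$ are therefore independent and identically distributed given $\eta_0$. It follows that
\[
\E\big[L^k_{-t,0}\cdot L^k_{0,t}\big]=-\E\big|\E[L^k_{0,t}|\eta_0]\big|^2\le0.
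\]
By the Baker--Campbell--Hausdorff formula, $L^k_{-t,t}-L^k_{-t,0}-L^k_{0,t}$ is a polynomial of weighted degree $k$ in the lower levels. If these satisfy the required bounds, then
\[
\|L^k_{0,2t}\|_2\le\sqrt2\,\|L^k_{0,t}\|_2+C(D_\e t)^{k/4}.
\]
For $k=3,4$ we have $L^k_{0,\e}=0$ and $\sqrt2<2^{k/4}$, so iteration proves the claim.

Every interval splits into grid intervals of distinct lengths $2^j\e$ and at most two pieces on which $B^\e$ is linear. On a linear piece of length $u\le\e$, the increment has size $u\e^{H-1}\le C(D_\e u)^{1/4}$. Subadditivity gives $\||\mathbf B_{s,t}|_{\rm cc}\|_q\le C_q(D_\e(t-s))^{1/4}$ whenever $0\le t-s\le1$. We conclude by Kolmogorov's criterion in the metric space $G^{(4)}(\R^d)$.
\end{proof}

Given $\theta\in(0,1]$, let $\tau$ be the largest multiple of $2\e$ such that $D_\e\tau\le\theta$, and set $a_\e\triangleq\E[(A^{12}_{0,\tau})^2]$. As $\e\to0$ with $\theta$ fixed, we have $\tau\to0$ and $\tau/\e\to\infty$. By Lemma \ref{lem:area},
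\begin{equation}
c\theta\le a_\e\le C\theta\quad\text{for small }\e,\label{eq:a}
\end{equation}
with $c,C$ independent of $\theta$. Define
\[
\mathcal L\triangleq\frac12\sum_{i<j}[F_i,F_j]^2.
\]
The first expansion below is a conditional version, for polygons, of the mechanism found by Hairer \cite{Hai25}.

\begin{prop}\label{prop:window}
Let $g\in C_c^\infty(M)$ and $i<j$, and let $\|\cdot\|$ be either of the norms in Lemma \ref{lem:euler}. Then
\begin{align}
\E[K_{0,\tau}g|\eta_0]&=g+a_\e\mathcal Lg+R,\label{eq:w1}\\
\E[A^{ij}_{0,\tau}K_{0,\tau}g|\eta_0]&=a_\e[F_i,F_j]g+R',\label{eq:w2}
\end{align}
where $(\E\|R\|^2+\E\|R'\|^2)^{1/2}\le C\theta^{5/4}+o(1)$ as $\e\to0$, with $C$ independent of $\theta$. This bound is uniform over bounded subsets of $C_c^\infty(M)$. In addition,
\begin{equation}
\big\|\E[A^{ij}_{0,\tau}|\eta_0,\eta_\tau]\big\|_2\to0.\label{eq:w3}
\end{equation}
\end{prop}

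\begin{proof}
In this proof, $o(1)$ denotes a random quantity tending to zero in every $L^q(\PP)$, and $N\triangleq N(B^\e|_{[0,\tau]})$. By Lemma \ref{lem:norm}, $\|N\|_q\le C_q\theta^{1/4}$.

We first remove the conditioning. On $[0,\tau]$, let $\bar B=\E[B^\e|\eta_0]$, let $\bar B'$ be a copy of $\bar B$ independent of $\eta$, and put $B'=B^\e-\bar B+\bar B'$. Then $B'$ has the law of $B^\e$ and is independent of $\eta_0$. Its signature satisfies
\[
\mathbf B'_{0,\tau}-\mathbf B_{0,\tau}=\int_0^\tau\mathbf B'_{0,s}\otimes\dd(\bar B'-\bar B)_s\otimes\mathbf B_{s,\tau},
\]
which is $o(1)$ by Lemmas \ref{lem:mean} and \ref{lem:norm}. Therefore
\begin{equation}
\E[\mathbf B_{0,\tau}|\eta_0]=\E[\mathbf B_{0,\tau}]+o(1).\label{eq:uncond}
\end{equation}
We now omit the subscript $(0,\tau)$. Since $L^1=o(1)$,
\begin{equation}
\mathbf B=1+L^2+L^3+L^4+\tfrac12L^2\otimes L^2+o(1).\label{eq:exp}
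\end{equation}
By stationarity and (R), $L^k$ and $-L^k$ have the same law, so $\E L^k=0$. Distinct areas are uncorrelated, as one sees by changing the sign of a component. Hence
\[
\E[\mathbf B|\eta_0]=1+\frac{a_\e}2\sum_{i<j}[e_i,e_j]^{\otimes2}+o(1),
\]
and Lemma \ref{lem:euler} gives (\ref{eq:w1}).

The same lemma and (\ref{eq:exp}) give
\[
K_{0,\tau}g=g+\sum_{k<l}A^{kl}[F_k,F_l]g+O(N^3+N^5)+o(1).
\]
Multiply by $A^{ij}$, which is $O(N^2)$. By the shuffle identity, $A^{ij}$ and $A^{ij}A^{kl}$ are linear functions of $\mathbf B$. Thus (\ref{eq:uncond}) applies to them and yields (\ref{eq:w2}).

Finally, distinct components of $B$ are independent given $(\eta_0,\eta_\tau)$. The conditional expectation in (\ref{eq:w3}) is therefore the area of the polygon $\E[B^\e|\eta_0,\eta_\tau]$. It is $O(\tau^{2H})$ in $L^2(\PP)$ by Lemma \ref{lem:mean}.
\end{proof}

\section{Loss of memory under measure-preserving flows}

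In this section $\mu$ is an invariant Radon measure. The functions annihilated by all brackets form the closed subspace
\[
\Hb\triangleq\{v\in L^2(\mu):\langle v,Vg\rangle=0\text{ for every bracket }V\text{ and }g\in C_c^\infty(M)\}.
\]
We shall show that every function orthogonal to $\Hb$ is averaged out in an arbitrarily short time.

On the Hilbert space $\mathbb H\triangleq L^2(\nu;L^2(\mu))$, define the contraction
\[
(Q_\e u)(\eta_0)\triangleq\E[K_{0,\e}u(\eta_\e)|\eta_0].
\]
Exchanging $\eta_0$ and $\eta_\e$ preserves their joint law and replaces $K_{0,\e}$ by its inverse, which is its adjoint. Hence $Q_\e$ is self-adjoint. By the Markov property, $(Q_\e^ku)(\eta_0)=\E[K_{0,k\e}u(\eta_{k\e})|\eta_0]$. We identify $L^2(\mu)$ with the elements of $\mathbb H$ which do not depend on $\eta$. For a grid time $s\ge0$ we then have
\begin{equation}
\E[g(Y^\e_{s+k\e})|\F_s]=(Q_\e^kg)(\eta_s,Y^\e_s).\label{eq:markov}
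\end{equation}

The key step concerns weak limits of functions with bounded energy.

\begin{lem}\label{lem:key}
Suppose that $v_\e\to v$ weakly in $\mathbb H$ along a sequence $\e\to0$, and that
\begin{equation}
\E\|K_{0,t}v_\e(\eta_t)-v_\e(\eta_0)\|_\mu^2\le Ct\qquad\text{for all }t\in2\e\mathbb N.\label{eq:energy}
\end{equation}
Let $\mathcal N\triangleq\{g\in C_c^\infty(M):\langle v,g\rangle=0\ \nu\text{-a.e.}\}$. Then:

\vspace{1mm}\noindent(i) [Commutators] $[F_i,F_j]g\in\mathcal N$ for all $i,j$ and all $g\in C_c^\infty(M)$;

\noindent(ii) [Propagation] if $g\in\mathcal N$, then $F_ig\in\mathcal N$ for all $i$.
\end{lem}

\begin{proof}
Since $K_{0,t}$ is unitary, (\ref{eq:energy}) implies that for every complex random variable $Z$ and $t\in2\e\mathbb N$,
\begin{equation}
\big|\E[Z\langle v_\e(\eta_t),g\rangle]-\E[Z\langle v_\e(\eta_0),K_{0,t}g\rangle]\big|\le C\|g\|_\mu\|Z\|_2\,t^{1/2}.\label{eq:test}
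\end{equation}
The two assertions come from two choices of $t$ and $Z$.

\vspace{2mm}\noindent(i) Take $t=\tau$ and $Z=\phi(\eta_0)A^{ij}_{0,\tau}$, where $\phi$ is bounded and $i<j$. The right hand side of (\ref{eq:test}) tends to zero. So does the first expectation, by (\ref{eq:w3}) and the boundedness of $v_\e$ in $\mathbb H$. By (\ref{eq:w2}), the second expectation equals
\[
a_\e\int\phi\,\langle v_\e,[F_i,F_j]g\rangle\,\dd\nu+O(\theta^{5/4})+o(1).
\]
In view of (\ref{eq:a}), we obtain $|\int\phi\langle v,[F_i,F_j]g\rangle\dd\nu|\le C\theta^{1/4}$. Let $\theta\to0$ and vary $\phi$.

\vspace{2mm}\noindent(ii) Take $t=2\e$. Fix $h\in\mathfrak h$ and $\Lambda>1$, and set
\[
f=\mathbf 1_{[1,\Lambda]}e_i,\qquad\lambda=2\int_1^\Lambda\kappa\,\dd\mathfrak m,\qquad\xi=\eta_t(f)-\eta_0(S_tf),\qquad Z=\xi\,e^{\mathrm i\eta_0(h)}.
\]
Then $\xi$ is independent of $\eta_0$ and $\|Z\|_2^2\le\lambda t$. After division by $t$, the right hand side of (\ref{eq:test}) is at most $C\lambda^{1/2}$, with $C$ independent of $\Lambda$. We compute the limits of the two terms on the left.

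Given $\eta_t$, the Gaussian family $\eta_0(\cdot)$ has mean $\eta_t(S_t\cdot)$ and covariance operator $1-S_{2t}$. Hence
\[
\E[Z|\eta_t]=\Big(\eta_t\big((1-S_{2t})f\big)-\mathrm i\big((1-S_{2t})S_tf,h\big)\Big)\,e^{\mathrm i\eta_t(S_th)-((1-S_{2t})h,h)/2}.
\]
Regard this as a function of $\eta_t$ and divide by $t$. As $f$ has compact support, the result converges in $L^2(\nu)$ to $2(\eta(\kappa f)-\mathrm i(\kappa f,h))e^{\mathrm i\eta(h)}$. On the other hand, $\langle v_\e,g\rangle\to0$ weakly in $L^2(\nu)$, because $g\in\mathcal N$. Therefore
\begin{equation}
t^{-1}\E[Z\langle v_\e(\eta_t),g\rangle]\to0.\label{eq:back}
\end{equation}

For the other term, write $K_{0,t}g=K(x)g$, where $x=(x_1,x_2)$ consists of the first two increments. For $0\le u\le t$ we have
\[
\E[\xi B^j_u]=\delta_{ij}\int_1^\Lambda\big(e^{-\kappa(t-u)}-e^{-\kappa(t+u)}\big)\dd\mathfrak m,
\]
so that $\E[\xi x^j_l]=\delta_{ij}(\lambda\e+o(\e))$ for $l=1,2$. These are also the conditional covariances given $\eta_0$. Let $\chi\in C_c^\infty(\R^{2d})$ equal one near the origin. The map $k(x)\triangleq\chi(x)K(x)g$ into $L^2(\mu)$ is continuously differentiable with compact support, and $\partial_{x^i_l}k(0)=F_ig$. Gaussian integration by parts gives
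\[
t^{-1}\E[\xi k(x)|\eta_0]=\sum_{l=1}^2t^{-1}\E[\xi x^i_l]\,\E[\partial_{x^i_l}k(x)|\eta_0]\longrightarrow\lambda F_ig\quad\text{in }\mathbb H.
\]
The cut-off can be removed, since $\PP(\chi(x)\ne1)$ decays faster than every power of $\e$. Consequently,
\begin{equation}
t^{-1}\E[Z\langle v_\e(\eta_0),K_{0,t}g\rangle]\to\lambda\int e^{\mathrm i\eta(h)}\langle v,F_ig\rangle\,\dd\nu.\label{eq:forward}
\end{equation}

Combining (\ref{eq:test}), (\ref{eq:back}) and (\ref{eq:forward}), we arrive at
\[
\Big|\int e^{\mathrm i\eta(h)}\langle v,F_ig\rangle\,\dd\nu\Big|\le C\lambda^{-1/2}.
\]
Since $H<1/2$, we have $\lambda\to\infty$ as $\Lambda\to\infty$, so the integral vanishes. The functions $e^{\mathrm i\eta(h)}$ are total in $L^2(\nu)$, and hence $F_ig\in\mathcal N$.
\end{proof}

\begin{rem}
The condition $H\le1/4$ enters only in (i), through $D_\e\to\infty$. In (ii), $\lambda$ is the rate of quadratic variation of the part of $B^i$ with relaxation rates in $[1,\Lambda]$.
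\end{rem}

\begin{thm}\label{thm:memory}
Let $g\in L^2(\mu)$ be orthogonal to $\Hb$.

\vspace{1mm}\noindent(i) [Decay] If $k=k(\e)$ satisfies $\liminf k\e>0$, then $\|Q_\e^kg\|_{\mathbb H}\to0$.

\noindent(ii) [Loss of memory] For $0\le s<t$, we have $\E[g(Y^\e_t)|\F_s]\to0$ in $L^2(\PP\otimes\mu)$.
\end{thm}

\begin{proof}
Put $v_\e=Q_\e^{2k}g$. For $t=j\e$ with $j$ even, the spectral theorem gives
\begin{align*}
\E\|K_{0,t}v_\e(\eta_t)-v_\e(\eta_0)\|_\mu^2&=2\langle v_\e,(1-Q_\e^j)v_\e\rangle_{\mathbb H}\\
&\le2\|g\|_\mu^2\sup_{0\le z\le1}z^{4k}(1-z^j)\le\frac{t}{2k\e}\|g\|_\mu^2.
\end{align*}
Thus Lemma \ref{lem:key} applies to every weak limit point $v$ of the bounded family $(v_\e)$. The identity $[F_i,V]f=F_i(Vf)-V(F_if)$ and induction on the length show that $Vf\in\mathcal N$ for every bracket $V$ and $f\in C_c^\infty(M)$. Hence $\bar v\triangleq\int v\,\dd\nu$ belongs to $\Hb$. Along the corresponding subsequence,
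\[
\|Q_\e^kg\|_{\mathbb H}^2=\langle v_\e,g\rangle_{\mathbb H}\to\langle\bar v,g\rangle=0.
\]
This proves (i). For (ii), apply (\ref{eq:markov}) at a grid time close to $(s+t)/2$. By invariance of $\mu$, the right hand side has norm $\|Q_\e^kg\|_{\mathbb H}$ in $L^2(\PP\otimes\mu)$. The claim follows from the tower property and Remark \ref{rem:grid}.
\end{proof}

\section{Uniform regularity of the laws}

Theorem \ref{thm:memory} involves an average over the initial point. To remove it, we show that the law of $Y^\e_s$ cannot concentrate on sets of small volume. In this section $M$ is compact, $\mu$ is an invariant probability measure with a smooth positive density, and $F_1,\dots,F_d$ together with their brackets span every tangent space.

We use the method of Nash \cite{Nas58}, which is insensitive to volume-preserving transport (cf. Lebeau--Michel \cite{LM15} for its use with hypoelliptic random walks). We begin with a geometric estimate.

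\begin{lem}\label{lem:density}
There exist $m\in\mathbb N$ and $\alpha>0$ with the following property. Let $\delta>0$, let $h>0$ be small enough in terms of $\delta$, and let $x_1,\dots,x_m$ be independent and uniform in the ball of radius $h$ in $\R^d$. For every $y\in M$, the law of $\Phi(x)y$ is the sum of a measure of mass at most $\delta$ and a measure with $\mu$-density at most $C_\delta h^{-\alpha}$.
\end{lem}

\begin{proof}
Fix a Riemannian metric, and let $\Delta(x,y)\triangleq\det(JJ^*)$, where $J$ is the differential of $x\mapsto\Phi(x)y$. Given $y$, choose a basis $V_1(y),\dots,V_n(y)$ of the tangent space among the $F_i$ and their brackets, with lengths $l_1,\dots,l_n$. Let $C_j(t)$ be the iterated group commutator of the flows $e^{tF_i}$ such that $C_j(t)=\mathrm{id}+t^{l_j}V_j+O(t^{l_j+1})$. The $j$-th partial derivative of
\[
(t_1,\dots,t_n)\mapsto C_1(t_1)\circ\cdots\circ C_n(t_n)y
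\]
is $l_jt_j^{l_j-1}(V_j(y)+O(|t|))$. For large $m$, this map is the composition of $x\mapsto\Phi(x)y$ with a linear map. Hence $\Delta(\cdot,y)$ vanishes to finite order at the origin. By compactness, we can choose $m$ and $p\ge1$ so that the Taylor polynomial of $\Delta(\cdot,y)$ of degree $p$ has norm bounded below uniformly in $y$.

On a product of unit balls, a polynomial of degree at most $p$ and norm one exceeds some $c_\delta$ in modulus outside a set of relative measure $\delta$. The Taylor remainder is $O(h^{p+1})$. By rescaling, $\Delta(x,y)\ge c_\delta h^p$ with probability at least $1-\delta$ when $h$ is small.

At a point where this inequality holds, a maximal minor of $J$ is at least $ch^{p/2}$ in modulus. Complete the map $x\mapsto\Phi(x)y$ with the remaining coordinates of $x$. Its first two derivatives are bounded, so the completed map is injective, with Jacobian at least $ch^{p/2}$, on a ball of radius $ch^{p/2}$. The set $\{\Delta\ge c_\delta h^p\}$ is covered by a number of such balls which is polynomial in $1/h$. The change of variables formula gives the density bound.
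\end{proof}

Let $T_h$ be the average of $K(x)$ over the ball $\{x\in\R^d:|x|\le h\}$. It is a self-adjoint Markov operator. Its Dirichlet form $\mathcal E_h(u)\triangleq\langle u,(1-T_h)u\rangle$ is half the average of $\|K(x)u-u\|_\mu^2$ over this ball.

\begin{lem}\label{lem:nash}
There is $h_0>0$ such that, whenever $h\le h_0$ is a positive integer multiple of $r>0$ and $u\in L^2(\mu)$ is a sub-probability density,
\begin{equation}
\|u\|_\mu^2\le C(h/r)^2\big(\|u\|_\mu^2-\|T_ru\|_\mu^2\big)+Ch^{-\alpha}.\label{eq:nash}
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:density} with $\delta=1/4$, the operator $T_h^m$ is a sum of two operators with non-negative kernels. The first has norm at most $1/4$ on $L^\infty$ and at most one on $L^1$, hence at most $1/2$ on $L^2$. The kernel of the second is bounded by $Ch^{-\alpha}$. Since $1-T_h^m\le m(1-T_h)$, we get
\[
\|u\|_\mu^2\le m\,\mathcal E_h(u)+\tfrac12\|u\|_\mu^2+Ch^{-\alpha}.
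\]
The relation $K(kx)=K(x)^k$ gives $\mathcal E_h\le(h/r)^2\mathcal E_r$. Finally, the spectral theorem for the groups $s\mapsto K(sx)$ shows that
\[
T_r\ge\inf_{\lambda\in\R}\int_0^1\cos(\lambda s)\,\dd(s^d)>-1.
\]
Thus $1-T_r\le C(1-T_r^2)$, and (\ref{eq:nash}) follows.
\end{proof}

\begin{prop}\label{prop:regular}
For $s,\delta>0$ there is a constant $C$ such that, for all small $\e$, all $y\in M$ and all Borel functions $\psi:\R^{\mathbb N}\times M\to[0,1]$,
\[
\E\,\psi\big(\eta_{s_\e},Y^\e_{s_\e}(y)\big)\le3\delta+C\|\psi\|_{L^2(\nu\otimes\mu)}.
\]
\end{prop}

\begin{proof}
Set $n=s_\e/\e$, $r=\e^H$ and $J=\lceil\e^{2H-1}\rceil$. We call the sets $\{lJ+1,\dots,lJ+m\}\subset[1,n]$ \textit{blocks}, and denote their union by $\mathcal S$. The number of blocks is comparable to $r^{-2}$.

\vspace{2mm}\noindent\textit{Step 1: independent increments inside the noise.} Let $(a_k)$ be supported in $[1,2n]$, with Fourier transform $\hat a$. We have $\sum_{j\ne0}|\rho(j)|(1-\cos j\omega)\ge c|\omega|^{1-2H}$ on $[-\pi,\pi]$. Moreover, the pairs with $|j-k|>2n$ in (\ref{eq:var}) contribute at least $cr^2n^{2H-1}\sum a_k^2$, and $n^{2H-1}\asymp1/J$. Therefore
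\[
\mathrm{Var}\Big(\sum_ka_kx_k^i\Big)\ge cr^2\int_{-\pi}^\pi|\hat a|^2w\,\dd\omega,\qquad w(\omega)\triangleq|\omega|^{1-2H}+1/J.
\]
Extend $w$ periodically and put $\omega_l=\omega+2\pi l/J$. The restriction of $a$ to a residue class modulo $J$ has Fourier transform bounded by $J^{-1}\sum_{l=1}^J|\hat a(\omega_l)|$. As $|\omega|^{2H-1}$ is integrable, $J^{-1}\sum_{l=1}^J1/w(\omega_l)\le C$. The Cauchy--Schwarz inequality and Parseval's identity yield
\begin{equation}
\mathrm{Var}\Big(\sum_ka_kx_k^i\Big)\ge cr^2\sum_{k\in\mathcal S}a_k^2.\label{eq:trace}
\end{equation}

Now let $X=\sum_{k=1}^na_kx^i_k$ and $X'=-\sum_{k=1}^na_kx^i_{2n+1-k}$. By (R), $\mathrm{Var}(X|\eta_{s_\e})=\frac12\mathrm{Var}(X-X')$. Hence (\ref{eq:trace}) also holds for this conditional variance. As far as the joint law of $(x_1,\dots,x_n,\eta_{s_\e})$ is concerned, we may thus write
\[
x_k=x_k'+c_0r\zeta_k\mathbf 1_{k\in\mathcal S},\qquad\E|x_k'|^2\le dr^2,
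\]
where $c_0>0$ and the $\zeta_k$ are independent standard Gaussian vectors, independent of $(x',\eta_{s_\e})$.

\vspace{2mm}\noindent\textit{Step 2: a first density bound.} Call a block good if $|x_k'|\le br$ for all its indices. If $b$ is large, Markov's inequality shows that at least half of the blocks are good with probability at least $1-\delta$. We condition on $(x',\eta_{s_\e})$ in this event. Then $(Y^\e_{k\e})$ is a Markov chain, and each of its transitions preserves $\mu$.

Consider the first good block. Outside an event of probability $\delta$, its increments lie in a ball of radius $Cr$, where their density is bounded by a constant multiple of the uniform one. Apply Lemma \ref{lem:density} with $\delta$ divided by that constant. After this block, the law of the chain is the sum of a measure of mass at most $2\delta$ and a measure with density $u\le C_1r^{-\alpha}$.

\vspace{2mm}\noindent\textit{Step 3: Nash iteration.} We follow the evolution of $z\triangleq\|u\|_\mu^2$. It starts below $C_1r^{-\alpha}$ and never increases. A step replaces $u$ by $\E K(-x_k)u$. It decreases $z$ by $\frac12\E\|K(-x_k)u-K(-\tilde x_k)u\|_\mu^2$, where $\tilde x_k$ is an independent copy of $x_k$ under the conditional law.

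In a good block, the density of $x_k$ dominates a fixed multiple of the uniform density on the ball of radius $r$. The decrease is then at least $c(\|u\|_\mu^2-\|T_ru\|_\mu^2)$. Let $h$ be the smallest multiple of $r$ for which the last term of (\ref{eq:nash}) is at most $z/2$. Since $z\le C_1r^{-\alpha}$, we have $h\le Cz^{-1/\alpha}$. In particular $h\le h_0$ as long as $z$ exceeds a constant $z_0$. By (\ref{eq:nash}), the decrease is then at least $cr^2z^{1+2/\alpha}$, so $z^{-2/\alpha}$ increases by at least $cr^2$.

There are at least $cr^{-2}$ such steps. Hence $z\le C$ at time $s_\e$, and the conditional expectation of $\psi$ is at most $2\delta+C\|\psi(\eta_{s_\e},\cdot)\|_\mu$. Taking expectations completes the proof.
\end{proof}

\section{Limits of the Wong--Zakai approximations}

\subsection{Measure-preserving systems}

It remains to pass from brackets to the group $\Gamma$. For this we use a standard condition from geometric control theory.

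\begin{defn}
The brackets are \textit{locally finitely generated} if every point has a neighbourhood on which all brackets are linear combinations, with smooth coefficients, of a fixed finite set of brackets.
\end{defn}

This condition holds when the fields are real analytic (cf. \cite{AS04}, Chapter 5). It also holds when the span of the brackets has constant dimension, and when the fields generate a finite-dimensional Lie algebra.

\begin{lem}\label{lem:loops}
If $\mu$ is invariant and the brackets are locally finitely generated, then every $v\in\Hb$ is $\Gamma$-invariant.
\end{lem}

\begin{proof}
Let $\mathcal D$ be the module of vector fields which are locally finite smooth combinations of brackets. We first recall an argument of Hermann \cite{Her62}. Let $X=x\cdot F$ and $\phi_t=e^{tX}$. Near a given compact set, choose generating brackets $V_a$ and write $[X,V_a]=\sum_bc_{ab}V_b$. Along trajectories in this set,
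\[
\partial_t\phi_t^*V_a=\sum_b(c_{ab}\circ\phi_t)\,\phi_t^*V_b.
\]
Solving this linear system expresses $\phi_t^*V_a$ as a combination of the $V_b$, with coefficients smooth in time and space. Therefore $\phi_t^*\mathcal D=\mathcal D$, and $\phi_t^*F_j-F_j=\int_0^t\phi_s^*[X,F_j]\dd s\in\mathcal D$.

Let $x$ be a closed polygon and put $\gamma_s=\Phi(sx)$ for $s\in[0,1]$. The vector field $Z_s\triangleq\partial_s\gamma_s\circ\gamma_s^{-1}$ equals
\[
\sum_k\Phi(sx_{k+1},\dots,sx_m)_*(x_k\cdot F).
\]
Modulo $\mathcal D$ this is $(\sum_kx_k)\cdot F=0$, so $Z_s\in\mathcal D$. Each summand preserves $\mu$, so $\int Z_sg\,\dd\mu=0$ for $g\in C_c^\infty(M)$. Writing $Z_s=\sum_ac_aV_a$ on a relatively compact open set, we have, for $g$ supported there,
\[
Z_sg=\sum_aV_a(c_ag)-g\sum_aV_ac_a.
\]
Integration against $\mu$ shows that $\sum_aV_ac_a=0$ $\mu$-almost everywhere on that set. It follows that $\langle v,Z_sg\rangle=0$ for all $g\in C_c^\infty(M)$. Consequently,
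\[
\partial_s\langle v,g\circ\gamma_s^{-1}\rangle=-\langle v,Z_s(g\circ\gamma_s^{-1})\rangle=0,
\]
and $v\circ\gamma_1=v$.
\end{proof}

We can now state the main theorem.

\begin{thm}\label{thm:main}
Let $0<H\le1/4$ and let $\mu$ be an invariant Radon measure.

\vspace{1mm}\noindent(i) [Identification of the limit] Suppose that the brackets are locally finitely generated. Let $0<t_1<\dots<t_k$, let $g_1,\dots,g_k\in L^2(\mu)\cap L^\infty(\mu)$, and let $G$ be a bounded random variable. Then (\ref{eq:limit}) holds in $L^2_{\rm loc}(\mu)$ as $\e\to0$.

\noindent(ii) [Absence of strong limits] Suppose instead that $\mu$ is finite and has full support, and let $t>0$. Then $Y^\e_t$ converges in $\PP\otimes\mu$-measure along some sequence $\e\to0$ if and only if $F_1,\dots,F_d$ commute.
\end{thm}

\begin{proof}
(i) We allow $G$ to depend on $y$, and prove convergence in $L^2(\mu)$ for all bounded $G\in L^2(\PP\otimes\mu)$. The assertion follows by multiplying with indicators of compact sets. We use induction on $k$, the case $k=0$ being trivial. The times in $Y^\e$ are rounded down to the grid as in Remark \ref{rem:grid}.

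The function $\Pi g_k$ is bounded, since it lies in the closed convex hull of $\{g_k\circ\gamma:\gamma\in\Gamma\}$. By Lemma \ref{lem:loops}, $g\triangleq g_k-\Pi g_k$ is orthogonal to $\Hb$. Put $Z_\e=\prod_{j<k}g_j(Y^\e_{t_j})$ and $G_s=\E[G|\F_s]$. For $t_{k-1}\le s<t_k$, where $t_0=0$, we have
\begin{equation}
\E[GZ_\e\,g(Y^\e_{t_k})]=\E\big[(G_{t_k}-G_s)Z_\e\,g(Y^\e_{t_k})\big]+\E\big[G_sZ_\e\,\E[g(Y^\e_{t_k})|\F_s]\big].\label{eq:split}
\end{equation}
The last term tends to zero in $L^2(\mu)$ by Theorem \ref{thm:memory}. The other term on the right is bounded in $L^2(\mu)$ by $C\|G_{t_k}-G_s\|_{L^2(\PP\otimes\mu)}$. This tends to zero as $s\uparrow t_k$, by left continuity of the filtration. We may therefore replace $g_k$ by $\Pi g_k$.

Since $Y^\e_t\circ e^{-B^\e_t\cdot F}\in\Gamma$, we have
\[
(\Pi g_k)(Y^\e_{t_k})=(\Pi g_k)\circ e^{B^\e_{t_k}\cdot F}\longrightarrow(\Pi g_k)\circ e^{B_{t_k}\cdot F}\quad\text{in }L^2(\PP\otimes\mu).
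\]
Absorbing the limit into $G$ reduces $k$ by one.

(ii) If the fields commute, then $Y^\e_t=e^{B^\e_t\cdot F}$ converges. Conversely, let $g=[F_i,F_j]f$ with $f\in C_c^\infty(M)$. Then $g$ is orthogonal to $\Hb$, so (\ref{eq:split}) with $k=1$ shows that $g(Y^\e_t)\to0$ weakly in $L^2(\PP\otimes\mu)$. Along a sequence for which $Y^\e_t$ converges in measure, this convergence is strong. As the norm of $g(Y^\e_t)$ equals $\|g\|_\mu$, we conclude that $g=0$.
\end{proof}

\begin{rem}
Some condition such as finite generation is needed in (i). If the fields commute near $y$, then for small $t$ we have $Y^\e_t(y)=e^{B^\e_t\cdot F}y$ with probability close to one, whatever the fields do elsewhere. Theorem \ref{thm:memory} remains valid in this situation.
\end{rem}

\subsection{Convergence from every initial point}

\begin{thm}\label{thm:every}
Let $0<H\le1/4$ and let $M$ be compact and connected. Assume one of the following.

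\vspace{1mm}\noindent(i) [Incompressible case] The fields preserve a probability measure $\pi$ with a smooth positive density, and the brackets span every tangent space.

\noindent(ii) [Compressible case] The Lie algebra generated by the fields $[F_i,F_j]$ spans every tangent space. Here $\pi$ denotes the unique invariant probability measure of the diffusion generated by $\mathcal L$.

\vspace{1mm}\noindent Then, for every $y\in M$ and $0<t_1<\dots<t_k$,
\[
\big(B,Y^\e_{t_1}(y),\dots,Y^\e_{t_k}(y)\big)\longrightarrow(B,\xi_1,\dots,\xi_k)\quad\text{in law},
\]
where $\xi_1,\dots,\xi_k$ have law $\pi$ and are independent of each other and of $B$.
\end{thm}

\begin{proof}
It suffices to show that, for smooth $g$ with $\int g\,\dd\pi=0$ and $0\le s<t$,
\begin{equation}
\sup_{y\in M}\big\|\E[g(Y^\e_{t_\e}(y))|\F_s]\big\|_1\to0.\label{eq:uniform}
\end{equation}
Indeed, (\ref{eq:split}) and induction then give $\E[G\prod_jg_j(Y^\e_{t_j}(y))]\to\E G\prod_j\int g_j\dd\pi$ for smooth $g_j$ and bounded $G$.

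\vspace{2mm}\noindent(i) Take $\mu=\pi$. Every $v\in\Hb$ has zero distributional derivative along all brackets, and is therefore constant. Let $u=(s+t)/2$ and $k=(t_\e-u_\e)/\e$. By (\ref{eq:markov}) and Proposition \ref{prop:regular}, the left hand side of (\ref{eq:uniform}) is at most
\[
\sup_{y\in M}\E\big|(Q_\e^kg)(\eta_{u_\e},Y^\e_{u_\e}(y))\big|\le3\delta\|g\|_\infty+C_\delta\|Q_\e^kg\|_{\mathbb H}
\]
for small $\e$. Apply Theorem \ref{thm:memory} and then let $\delta\to0$.

\vspace{2mm}\noindent(ii) Let $P_u=e^{u\mathcal L}$. By H\"ormander's theorem and the strong maximum principle, $P_u$ has a smooth positive kernel. Hence $\pi$ is unique and $\|P_ug\|_\infty\to0$ as $u\to\infty$.

Fix $T\ge1$ and $\theta\in(0,1]$. With $\tau$ and $a_\e$ as in Section 3, put
\[
n=\lceil T/a_\e\rceil\le CT/\theta,\qquad s_j=t_\e-(n-j)\tau,\qquad g_j=P_{(n-j)a_\e}g.
\]
The functions $g_0,\dots,g_n$ lie in a bounded subset of $C^\infty(M)$ which depends only on $g$ and $T$. Moreover, $g_j=g_{j+1}+a_\e\mathcal Lg_{j+1}+O(\theta^2)$. By (\ref{eq:w1}) and the Markov property,
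\[
\big\|\E[g_{j+1}(Y^\e_{s_{j+1}})|\F_{s_j}]-g_j(Y^\e_{s_j})\big\|_1\le C_T\theta^{5/4}+o(1),
\]
uniformly in $y$ and $j$. For small $\e$ we have $s_0>s$. Summing over $j$, we bound the upper limit of the left hand side of (\ref{eq:uniform}) by $C_T\theta^{1/4}+\|P_Tg\|_\infty$. Let $\theta\to0$ and then $T\to\infty$.
\end{proof}

\subsection{Linear equations and mixing}

For linear equations, the hypotheses of Theorem \ref{thm:main}(i) are always satisfied.

\begin{cor}\label{cor:linear}
Let $0<H\le1/4$, let $E_1,\dots,E_d$ be arbitrary real $n\times n$ matrices, and let $Y^\e$ solve $\dd Y^\e=\sum_iY^\e E_i\,\dd B^{\e,i}$ with $Y^\e_0=I$. Let $\bar\Gamma$ be the closure in $GL_n(\R)$ of the group
\[
\{e^{x_1\cdot E}\cdots e^{x_m\cdot E}:m\ge1,\ x_1+\dots+x_m=0\}.
\]
(i) If $\bar\Gamma$ is compact, then for $0<t_1<\dots<t_k$,
\[
(B,Y^\e_{t_1},\dots,Y^\e_{t_k})\longrightarrow(B,e^{B_{t_1}\cdot E}\xi_1,\dots,e^{B_{t_k}\cdot E}\xi_k)\quad\text{in law},
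\]
where the $\xi_j$ are Haar distributed on $\bar\Gamma$ and are independent of each other and of $B$.

\noindent(ii) Otherwise, $|Y^\e_t|\to\infty$ in probability for every $t>0$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} on $GL_n(\R)$ with its Haar measure and with compactly supported continuous $g_j$. In case (i), $\Pi g(y)=\int_{\bar\Gamma}g(y\gamma)\dd\gamma$. In case (ii), $\Pi=0$, because $\langle v(\cdot\,\gamma),v\rangle\to0$ as $\gamma$ leaves compact sets, for every $v\in L^2$.

Since $Y^\e_t(y)=yY^\e_t$, the left hand side of (\ref{eq:limit}) is equicontinuous in $y$. The convergence therefore holds at $y=I$. This proves (i), and shows in case (ii) that $Y^\e_t$ leaves every compact subset of $GL_n(\R)$ in probability. As $\det Y^\e_t=\exp(B^\e_t\cdot\mathrm{tr}E)$ has a positive limit, the norm must diverge.
\end{proof}

For the rolling ball, $E_1$ and $E_2$ generate the rotations about two horizontal axes. Then $\bar\Gamma$ is a non-trivial normal subgroup of $SO(3)$, and hence is the whole group.

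Under a condition on the two-point motion, the averaging takes place for each typical realisation of the noise. In other words, a transported scalar is mixed instantly in the limit.

\begin{cor}
Let $0<H\le1/4$ and let $\mu$ be an invariant probability measure with a smooth positive density. Suppose that the brackets of the fields $(F_i,F_i)$ span the tangent spaces of $M\times M$ on a connected open set of full measure. Then, for $f,g\in L^2(\mu)$ and $t>0$,
\[
\int f(y)g(Y^\e_t(y))\,\dd\mu(y)\longrightarrow\int f\,\dd\mu\int g\,\dd\mu\quad\text{in }L^2(\PP).
\]
\end{cor}

\begin{proof}
We may assume that $g$ has mean zero. On $M\times M$ the space $\Hb$ consists of the constants, so $g\otimes g$ is orthogonal to it. The second moment of the left hand side is the inner product of $f\otimes f$ with the function $(y,y')\mapsto\E[g(Y^\e_t(y))g(Y^\e_t(y'))]$. It tends to zero by Theorem \ref{thm:memory}.
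\end{proof}

\begin{rem}
The self-adjointness of $Q_\e$ relies on the use of polygons on a uniform grid and on the absence of a drift. Other approximations are not treated here. We also leave open the limit for systems which neither satisfy the hypotheses of Theorem \ref{thm:main}(i) nor those of Theorem \ref{thm:every}(ii).
\end{rem}

\end{document}
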